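# Exact Lyapunov exponents and exact dimension for bifurcation currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Thélin, Gauthier and Vigny proved that a marked point has lower Lyapunov exponent at least ½ log d at almost every parameter for its bifurcation current. We prove that the exponent exists, equals the Lyapunov exponent of the measure of maximal entropy, and obeys a law of the iterated logarithm. This holds in every holomorphic family and for all higher bifurcation currents. We also compute the pointwise dimension of these currents. In particular, almost every rational map for the bifurcation measure is Collet–Eckmann.

## 1. Introduction

Let $(f_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family of rational maps of degree $d\ge2$ over a connected complex manifold of dimension $m$. Let $\mu_\lambda$ be the measure of maximal entropy of $f_\lambda$, and let $f^\#$ denote the norm of the derivative in the spherical metric. Put
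$$L(\lambda)=\int\log f_\lambda^\#\,d\mu_\lambda\ \ge\tfrac12\log d,\qquad v(\lambda)=\lim_{n\to\infty}\frac1n\int\big(\log (f^n_\lambda)^\#-nL(\lambda)\big)^2d\mu_\lambda .$$

A *marked point* is a holomorphic map $a:\Lambda\to\mathbb P^1$. Its bifurcation current $T_a$ is the pull-back of the fibered Green current $\widehat T$ by $\lambda\mapsto(\lambda,a(\lambda))$. We call $a$ *non-precritical* if there is no $n\ge0$ such that $f^n_\lambda(a(\lambda))$ is critical for all $\lambda$.

### Previous results

For a non-precritical marked point in an algebraic family, De Thélin, Gauthier and Vigny [DGV] proved that
$$\liminf_{n\to\infty}\frac1n\log(f^n_\lambda)^\#(a(\lambda))\ge\frac12\log d$$
almost everywhere for the trace measure of $T_a$. When $m=1$ they obtained the bound $\log d/D_U^*$ on $U\subset\Lambda$. Here $D_U^*\le 2$ is the upper packing dimension of $T_a$ in $U$, which they left undetermined. To my knowledge these are the best general bounds. The other closely related results are the following.

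* In the family $z^d+\lambda$, almost every parameter for harmonic measure is Collet–Eckmann (Graczyk–Świątek [GS1], Smirnov [Sm]), with exponent exactly $\log d$ [GS2].
* Almost every polynomial for the bifurcation measure satisfies the weaker *topological* Collet–Eckmann condition (Dujardin–Favre [DF]).
* Over algebraic curves, Ji and Xie [JX] proved almost sure polynomial recurrence to the critical set, with an explicit exponent. Using [DGV], they obtained the full Collet–Eckmann condition and a phase–parameter similarity when the active critical points have proportional bifurcation measures.
* The support of the bifurcation measure of rational maps contains a set of Collet–Eckmann maps of positive volume [AGMV]. Gauthier [Ga] estimated the pointwise dimension of this measure at Misiurewicz parameters.
* De Thélin [DT] proved an exponential mixing property for pull-backs of a fixed measure by the iterates of marked points.

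### New results

Let $a_1,\dots,a_k$ be non-precritical marked points, with $1\le k\le m$. Write $a_{i,n}(\lambda)=f^n_\lambda(a_i(\lambda))$ and $\mathbf a_n=(a_{1,n},\dots,a_{k,n})$. Let $\beta$ be a Hermitian form on $\Lambda$, and consider the trace measure
$$\nu=T_{a_1}\wedge\dots\wedge T_{a_k}\wedge\beta^{m-k}.$$
The case $k=1$ is the measure studied in [DGV]. A formula containing $\pm$ is asserted for both signs.

**Theorem A.** *For $\nu$-almost every $\lambda$ and every $i$,*
$$\lim_{n\to\infty}\frac1n\log (f^n_\lambda)^\#(a_i(\lambda))=L(\lambda),$$
*and more precisely*
$$\limsup_{n\to\infty}\ \pm\frac{\log (f^n_\lambda)^\#(a_i(\lambda))-nL(\lambda)}{\sqrt{2n\log\log n}}=\sqrt{v(\lambda)} .$$
*Moreover, $f_\lambda^\#(a_{i,n}(\lambda))\ge n^{-A}$ for some $A$ and all large $n$, and the sequence $(\mathbf a_n(\lambda))_n$ is equidistributed with respect to $\mu_\lambda^{\otimes k}$.*

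**Theorem B.** *For $\nu$-almost every $\lambda$, all $k$ singular values of the differential $D\mathbf a_n(\lambda)$ are $e^{nL(\lambda)+o(n)}$, and*
$$\lim_{r\to0}\frac{\log\nu(B(\lambda,r))}{\log r}=\Delta(\lambda):=2(m-k)+\frac{k\log d}{L(\lambda)} .$$
*More precisely,*
$$\limsup_{r\to0}\ \pm\frac{\log\big(\nu(B(\lambda,r))/r^{\Delta(\lambda)}\big)}{\sqrt{2\log\frac1r\,\log\log\log\frac1r}}=\frac{\log d}{L(\lambda)}\sqrt{\frac{k\,v(\lambda)}{L(\lambda)}} .$$

For $m=1$ this identifies the constant of [DGV] as $D_U^*=\operatorname{ess\,sup}_U(\log d/L)$. The last formula is a parametric counterpart of the law of Przytycki, Urbański and Zdunik [PUZ].

**Corollary C.** *Let $\mu_{\rm bif}=(dd^cL)^{2d-2}$ be the bifurcation measure on the moduli space of rational maps of degree $d$. For $\mu_{\rm bif}$-almost every $f$:*

1. *every critical value has Lyapunov exponent $L(f)$, so $f$ is Collet–Eckmann;*
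2. *the critical orbits are jointly equidistributed for $\mu_f^{\otimes(2d-2)}$;*
3. *$\mu_{\rm bif}$ has pointwise dimension $(2d-2)\log d/L(f)$ at $f$.*

*On the moduli space of polynomials of degree $d$, the bifurcation measure has exact dimension $d-1$, and almost surely every finite critical value has exponent $\log d$.*

The main tool is a correlation estimate that is uniform in the length of the past (§3). It yields a martingale approximation (§4), which also works in $\mathbb P^s$. Theorem B requires in addition almost sure transversality (§5) and a rescaling argument (§6).

## 2. A general theorem

In §§2–4, $(f_\lambda)$ is a holomorphic family of endomorphisms of $\mathbb P^s$ of algebraic degree $d\geq 2$, with equilibrium measures $\mu_\lambda$. Put $X=(\mathbb P^s)^k$, $q=sk$ and
$$F(\lambda,z_1,\dots,z_k)=(\lambda,f_\lambda(z_1),\dots,f_\lambda(z_k)).$$
Let $\omega$ be the sum of the Fubini–Study forms of the factors, scaled so that $\int_X\omega^q=1$. The smooth semipositive forms $T_\ell=d^{-\ell}(F^\ell)^*\omega$ converge to the Green current $T$. Locally in $\lambda$,
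$$T_\ell=\omega+dd^cg_\ell,\qquad T=\omega+dd^cg,\qquad |g-g_\ell|\le Cd^{-\ell},$$
and $g$ is Hölder continuous. The slice of $T^q$ over $\lambda$ is $\mu_\lambda^{\otimes k}$. See [DS] for these facts.

For a function $\phi$ on $\Lambda\times X$, set $\bar\phi(\lambda)=\int\phi(\lambda,\cdot)\,d\mu_\lambda^{\otimes k}$. Let $J_i(\lambda,z)$ be the modulus of the complex Jacobian of $f_\lambda$ at $z_i$ in the Fubini–Study metric. It is locally Lipschitz, and it equals $f_\lambda^\#(z_i)$ when $s=1$.

**Theorem D.** *Let $R$ be any closed positive current of bidimension $(q,q)$ on $\Lambda\times X$, and let $\sigma=R\wedge T^q$. Let $\varphi=\psi+\sum_ic_i\log J_i$, with $\psi$ locally Lipschitz and $c_i\in\mathbb R$. Then*
$$v_\varphi(\lambda)=\lim_{n\to\infty} \frac1n\operatorname{Var}_{\mu_\lambda^{\otimes k}}\Big(\sum_{j<n}\varphi\circ F^j(\lambda,\cdot)\Big)$$
*exists for every $\lambda$. For $\sigma$-almost every $x=(\lambda,z)$, the following hold.*

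**(a)** *There are $A,n_0$ such that $J_i(F^nx)\ge n^{-A}$ for all $i$ and all $n\ge n_0$.*

**(b)** *The sums $S_n=\sum_{j=n_0}^{n-1}\varphi(F^jx)-n\bar\varphi(\lambda)$ satisfy*
$$\limsup_{n\to\infty}\frac{\pm S_n}{\sqrt{2n\log\log n}}=\sqrt{v_\varphi(\lambda)},\qquad \max_{|h|\le n^{2/3}}|S_{n+h}-S_n|=O(n^{2/5}).$$

**(c)** *The orbit of $z$ is equidistributed for $\mu_\lambda^{\otimes k}$.*

**(d)** *Let $L_1\ge\dots\ge L_s$ be the Lyapunov exponents of $\mu_\lambda$. The singular values of $Df_\lambda^n$ at $f_\lambda^{n_0}(z_i)$ lie between $e^{nL_s-o(n)}$ and $e^{nL_1+o(n)}$.*

Since $L_s\ge\frac12\log d$ by [BD], part (d) is a Collet–Eckmann property in any dimension.

### Conventions and standard facts

All our statements are local in $\lambda$ and independent of the metric on $\Lambda$. We therefore fix coordinate balls $B\Subset B'\Subset\Lambda$ and take $\beta=dd^c|\lambda|^2$. We write $\mathrm d$ for the exterior derivative. We fix a smooth function $\zeta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

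Embed $W=\overline B\times X$ smoothly in a Euclidean space. A Hölder function $\phi$ on $W$ extends to that space with comparable norm. Convolution then gives smooth functions $\phi^\epsilon$ with
$$\|\phi-\phi^\epsilon\|_\infty\le C\epsilon^\alpha\|\phi\|_{C^\alpha},\qquad\|\phi^\epsilon\|_{C^2}\le C\epsilon^{-2}\|\phi\|_{C^\alpha}.\tag{1}$$

We use two standard facts about a closed positive current $R$ of bidimension $(q,q)$ and finite mass $\|R\|$; see [De, Ch. III]. Test functions and forms are supported in a fixed compact set. Call a collection of closed positive $(1,1)$-currents *bounded* if its members have continuous, uniformly bounded potentials on a fixed finite atlas.

**(P1)** Let $\Xi_j,\Xi_j'$ and a smooth form $\Theta$ belong to a bounded collection. Suppose that $\Xi_j-\Xi'_j=dd^ce_j$ with $|e_j|\le\epsilon$. If $h$ is a test function with $\pm dd^ch\le K\Theta$, then
$$\Big|\int h\,R\wedge(\Xi_1\wedge\dots\wedge\Xi_q-\Xi'_1\wedge\dots\wedge\Xi'_q)\Big|\le CK\epsilon\|R\|.$$
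To see this, change one factor at a time, move $dd^c$ from $e_j$ to $h$, and apply the Chern–Levine–Nirenberg (CLN) inequality.

**(P2)** For every Hermitian form $\Gamma$ and every test $2q$-form $\Omega$,
$$|\langle R,\Omega\rangle|\le C\int|\Omega|_\Gamma\,R\wedge\Gamma^q,$$
where $C$ depends only on the dimensions. This holds because, in an orthonormal frame, the coefficients of $R$ are dominated by its trace.

Put $\phi_{[\ell]}(\lambda)=\int_{\{\lambda\}\times X}\phi\,T_\ell^q$. We have $\|T_\ell\|_{C^2}\le Ce^{C\ell}$. Together with (P1) on each fibre, this gives
$$\|\bar\phi-\phi_{[\ell]}\|_\infty\le Cd^{-\ell}\|\phi\|_{C^2},\qquad\|\phi_{[\ell]}\|_{C^2}\le Ce^{C\ell}\|\phi\|_{C^2}.\tag{2}$$

The next lemma is a locally uniform form of known estimates; compare [DNS].

**Lemma 1.** *There are $\alpha\in(0,1)$ and $C$ such that:*

1. *$\|\bar\phi\|_{C^\alpha}\le C\|\phi\|_{\rm Lip}$ for every Lipschitz function $\phi$ on $W$;*
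2. *$\mu_\lambda^{\otimes k}\{J_i<t\}\le Ct^\alpha$ for all $\lambda\in \overline B$ and $t>0$.*

*Proof.* If $\|\phi\|_{\rm Lip}\le1$, then (1) and (2) give
$$|\bar\phi(\lambda)-\bar\phi(\lambda')|\le C\epsilon+C\epsilon^{-2}\big(d^{-\ell}+e^{C\ell}|\lambda-\lambda'|\big).$$
Optimizing in $\ell$ and then in $\epsilon$ proves the first assertion.

For the second, assume $t\le 1$ and take a homogeneous lift $\tilde f_\lambda$. For a lift $\tilde z$ of $z_i$,
$$J_i=d^{-1}|\det D\tilde f_\lambda(\tilde z)|\,\|\tilde z\|^{s+1}\|\tilde f_\lambda(\tilde z)\|^{-s-1}.$$
Thus $\log(J_i^2+t^2)$ is $C\omega$-plurisubharmonic on each fibre, with $C$ independent of $t$ and $\lambda$. Also, the polynomials $\det D\tilde f_\lambda$ form a compact family of nonzero polynomials. So $\{J_i<t\}$ has volume at most $Ct^\kappa$ in each fibre, for some $\kappa\in(0,1]$.

Let $\phi=\log(J_i^2+2t^2)-\log(J_i^2+t^2)$. Then $0\le\phi\le\min(1,t^2/J_i^2)$, so $\phi_{[\ell]}\le Ce^{C\ell}t^{\kappa/2}$. On a fibre, $dd^c\phi$ is a difference of two closed positive forms in a fixed cohomology class. Stokes' formula therefore gives $|\bar\phi-\phi_{[\ell]}|\le Cd^{-\ell}$. Since $\phi\ge\log\frac32$ on $\{J_i<t\}$, optimizing in $\ell$ finishes the proof. ∎

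We fix $\alpha$ from now on, small enough that $g$ is also $\alpha$-Hölder.

## 3. The correlation estimate

We measure functions of the orbit up to time $n$ with the Kähler form
$$\Theta_n=\beta+\sum_{j=0}^n(F^j)^*\omega$$
and the norm
$$\|\Psi\|_{(n)}=\sup\big(|\Psi|+|\mathrm d\Psi|_{\Theta_n}+|dd^c\Psi|_{\Theta_n}\big).$$
Two properties matter. First, $\|\phi\circ F^j\|_{(n)}\le C\|\phi\|_{C^2}$ for all $j\le n$, because $F$ is holomorphic and $(F^j)^*(\beta+\omega)\le\Theta_n$. Second, the forms $d^{-n}\Theta_n=d^{-n}\beta+\sum_{j\le n}d^{j-n}T_j$ form a bounded collection.

**Proposition 2.** *There are $C$ and $\theta<1$ such that, for all $n,p\ge0$, all smooth $\Psi$ with compact support in $B\times X$, and all $\phi\in C^\alpha(W)$,*
$$\Big|\int\Psi\cdot(\phi\circ F^{n+p}-\bar\phi)\,d\sigma\Big|\le C\theta^p\,\|\Psi\|_{(n)}\|\phi\|_{C^\alpha}.$$
*The constants depend on $R$ only through an upper bound for its mass on $B'\times X$.*

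*Proof.* By (1), it suffices to prove the estimate with $\|\phi\|_{C^2}$ on the right, since regularization only changes $\theta$. Assume $\|\Psi\|_{(n)}\le1$ and $\|\phi\|_{C^2}\le1$. Put $N=n+p$, and let $\ell\geq 0$ be an integer to be chosen.

*Step 1: smoothing the Green current.* By (2), replacing $\bar\phi$ by $\phi_{[\ell]}$ costs $O(d^{-\ell})$. We have
$$\pm dd^c(\Psi\cdot\phi\circ F^N)\le C\Theta_N,\qquad\pm dd^c(\Psi\phi_{[\ell]})\le Ce^{C\ell}\Theta_n .$$
By (P1), replacing $T^q$ by $T_{N+\ell}^q$ then costs at most $Cd^{-N-\ell}(d^N+e^{C\ell}d^n)$. So, up to an error $O(d^{-\ell}+e^{C\ell}d^{-p})$, our integral equals
$$I=d^{-Nq}\big\langle R,\Psi\,(F^N)^*\Omega\big\rangle,\qquad\Omega=(\phi-\phi_{[\ell]})\,T_\ell^q .$$

*Step 2: a fibrewise primitive.* The restriction $\Omega_\lambda$ of $\Omega$ to each fibre is a top-degree form with integral zero. Hence $\Omega_\lambda=\mathrm d\gamma_\lambda$, where $\gamma_\lambda=\mathrm d^*\mathcal G\,\Omega_\lambda$ and $\mathcal G$ is the Green operator of the Laplacian of $(X,\omega)$. The operator $\mathrm d^*\mathcal G$ has an integrable kernel, so it is bounded in the sup norm. It also commutes with derivatives in $\lambda$.

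Regard $(\gamma_\lambda)$ as a smooth form $\gamma$ on $B\times X$, and put $\Omega'=\Omega-\mathrm d\gamma$. Every term of $\Omega'$ contains a factor $\mathrm d\lambda_j$ or $\mathrm d\bar\lambda_j$. Its coefficients come from those of $\Omega$ and from first $\lambda$-derivatives of $\gamma$. Therefore
$$\|\gamma\|_\infty+\|\Omega'\|_\infty\le C\|\Omega\|_{C^1}\le Ce^{C\ell}.$$
Since $R$ is closed,
$$I=d^{-Nq}\big\langle R,\ \Psi\,(F^N)^*\Omega'-\mathrm d\Psi\wedge(F^N)^*\gamma\big\rangle .$$

*Step 3: an adapted metric.* Let $\Gamma=d^p\Theta_n+(F^N)^*\omega$. The forms $d^{-N}\Gamma$ form a bounded collection, so CLN gives
$$\int_{B\times X}R\wedge\Gamma^q\le Cd^{Nq}.$$
Since $\Gamma\ge d^p\Theta_n$, we have $|\mathrm d\Psi|_\Gamma\le d^{-p/2}$. Since $\Gamma\ge(F^N)^*(d^p\beta+\omega)$, we have
$$|(F^N)^*\gamma|_\Gamma\le Ce^{C\ell},\qquad|(F^N)^*\Omega'|_\Gamma\le Ce^{C\ell}d^{-p/2}.$$
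The gain in the last bound comes from the factor $\mathrm d\lambda_j$ or $\mathrm d\bar\lambda_j$. Now (P2) gives $|I|\le Ce^{C\ell}d^{-p/2}$.

Altogether, the integral is $O(d^{-\ell}+e^{C\ell}d^{-p/2})$. Take $\ell=\lfloor cp\rfloor$ with $c>0$ small. ∎

**Lemma 3.** *Let $\phi_n\ge0$ be functions on $W$ whose $C^\alpha$ norms grow at most polynomially, and suppose that $\sum_n\sup_B\bar\phi_n<\infty$. Then $\phi_n(F^nx)\to0$ for $\sigma$-almost every $x\in B\times X$.*

*Proof.* Let $\chi(\lambda)\ge0$ be a test function on $B$. Proposition 2, with $\Psi=\chi$ and $(0,n)$ in place of $(n,p)$, gives $\sum_n\int\chi\cdot\phi_n\circ F^n\,d\sigma<\infty$. ∎

## 4. Proofs of Theorems D and A

### Recurrence and truncation

Put $A=10/\alpha$. By Lemma 1, Lemma 3 applies to $\phi_n=\zeta(n^AJ_i/2)$. This proves (a).

For $j\ge1$, let $\varphi_j=\psi+\sum_ic_i\log\max(J_i,j^{-A})$, and write $l_j=\log(j+2)$. Then, uniformly in $\lambda\in \overline B$,
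$$\|\varphi_j\|_\infty\le Cl_j,\qquad\|\varphi_j\|_{\rm Lip}+\|\bar\varphi_j\|_{C^\alpha}\le Cj^A,\qquad\|\varphi-\varphi_j\|_{L^2(\mu_\lambda^{\otimes k})}\le Cj^{-5}.\tag{3}$$
The last bound follows by integrating the tail estimate of Lemma 1. By (a), almost surely $\varphi(F^jx)=\varphi_j(F^jx)$ for all large $j$.

Let $\rho_h(\lambda)$ be the covariance of $\varphi$ and $\varphi\circ F^h$ for the invariant measure $\mu_\lambda^{\otimes k}$. For $h\geq1$, replacing $\varphi$ by $\varphi_h$ changes it by $O(h^{-5})$. Smoothing the first factor at a polynomially small scale has the same cost. Now apply Proposition 2, on a slightly larger ball, with $R=[\{\lambda\}\times X]$ and $n=0$. We obtain
$$|\rho_h(\lambda)|\le C(h+1)^{-5}$$
uniformly in $\lambda$. Thus $v_\varphi$ exists, equals $\rho_0+2\sum_{h\ge1}\rho_h$, and is bounded and measurable.

### A filtration

The measure $\sigma$ need not be invariant, and a single point $F^jx$ may determine the whole orbit. We therefore observe the orbit through a small noise.

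Let $\chi\ge0$ be a test function on $B$ with $\int\chi\,d\sigma=1$. Let $x=(\lambda,z)$ be a random point with law $\chi\sigma$, and put $x_j=F^jx$. Let $Z_j$ be standard Gaussian vectors in the Euclidean space containing $W$, independent of each other and of $x$. Define
$$\epsilon_j=e^{-l_j^2},\qquad Y_j=x_j+\epsilon_jZ_j .$$
Let $\mathcal F_n$ be the σ-algebra generated by $Y_1,\dots,Y_n$, trivial for $n\le0$. Write $\mathbb E_n=\mathbb E[\,\cdot\mid\mathcal F_n]$. The $\Lambda$-component of $Y_j$ tends to $\lambda$ almost surely. So the martingale convergence theorem gives
$$\mathbb E_n[v_\varphi(\lambda)]\to v_\varphi(\lambda)\quad\text{almost surely.}\tag{4}$$

We claim that, for $\phi\in C^\alpha(W)$, $j\ge1$ and $n,p\ge0$,
$$\|\phi(x_j)-\mathbb E_j\phi(x_j)\|_{L^1}\le C\epsilon_j^\alpha\|\phi\|_{C^\alpha},\tag{5}$$
$$\big\|\mathbb E_n[\phi(x_{n+p})-\bar\phi(\lambda)]\big\|_{L^1}\le Ce^{3l_n^2}\theta^p\|\phi\|_{C^\alpha}.\tag{6}$$

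For (5), extend $\phi$ to the Euclidean space and compare $\phi(x_j)$ with the $\mathcal F_j$-measurable variable $\phi(Y_j)$.

For (6), test against $w(Y_1,\dots,Y_n)$, where $w$ is Borel and $|w|\le1$. Integrating out the noise replaces this variable by $H(x_1,\dots,x_n)$, where $H$ is a Gaussian convolution of $w$. All partial derivatives of $H$ of order at most two are $O(\epsilon_n^{-2})$. By the chain rule, the function $\Psi=\chi\cdot H(F,\dots,F^n)$ satisfies
$$\|\Psi\|_{(n)}\le C(n+1)^2\epsilon_n^{-2}\le Ce^{3l_n^2}.$$
Proposition 2 now gives (6).

### Martingale approximation

We adapt Gordin's method [Go]. Put
$$\xi_j=\varphi_j(x_j)-\bar\varphi_j(\lambda),\qquad p_j=\lceil l_j^3\rceil,\qquad\eta_j=\mathbb E_j\xi_j-\mathbb E_{j-p_j}\xi_j .$$
Then $\eta_j$ is $\mathcal F_j$-measurable, $|\eta_j|\le Cl_j$, and $\mathbb E_{j-p_j}\eta_j=0$. By (3), (5) and (6),
$$\|\xi_j-\eta_j\|_{L^1}=O(j^{-K})\quad\text{for every }K.\tag{7}$$

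Define $M_n=\sum_{j\ge1}\mathbb E_n\eta_j$. The terms with $j\le n$ equal $\eta_j$, and those with $j-p_j\ge n$ vanish. There are $O(l_n^3)$ other terms, each of size $O(l_n)$. So $(M_n)$ is a martingale with $M_0=0$, and
$$\Big|M_n-\sum_{j\le n}\eta_j\Big|\le Cl_n^4,\qquad|M_n-M_{n-1}|\le Cl_n^4 .\tag{8}$$
From (a), (3), (7) and (8) we get
$$S_n=M_n+O(l_n^4)\quad\text{almost surely.}\tag{9}$$

**Lemma 4.** *Let $V_n=\sum_{j\le n}\mathbb E_{j-1}[(M_j-M_{j-1})^2]$. Then $V_n/n\to v_\varphi(\lambda)$ almost surely.*

*Proof.* For a large integer $b$, put $n=b^2$, $n'=(b+1)^2$, and
$$\mathcal I=\{j:\ n+l_n^4\le j\le n'\},\qquad\Sigma=\sum_{j\in \mathcal I}\eta_j .$$
By (8), $|M_{n'}-M_n-\Sigma|\le Cl_n^5$. Take $i\le j$ in $\mathcal I$ and put $h=j-i$.

If $h\ge p_{n'}$, conditioning first on $\mathcal F_{j-p_j}$ gives $\mathbb E_n[\eta_i\eta_j]=0$.

If $h<p_{n'}$, write $\xi_i\xi_j=\phi(x_i)$, where
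$$\phi=(\varphi_i-\bar\varphi_i)\cdot(\varphi_j-\bar\varphi_j)\circ F^h .$$
By (3), $\|\phi\|_{C^\alpha}\le e^{Cl_n^3}$ and $\bar\phi=\rho_h+O(n^{-5})$. Since $i-n\ge l_n^4$, estimates (6) and (7) give
$$\|\mathbb E_n[\eta_i\eta_j-\rho_h(\lambda)]\|_{L^1}=O(n^{-5}).$$

There are $O(n)$ pairs $(i,j)$, so the total errors are summable in $b$ in $L^1$. They therefore tend to zero almost surely. Also, uniformly in $\lambda$,
$$\sum_{|h|<p_{n'}}(|\mathcal I|-|h|)\,\rho_{|h|}=|\mathcal I|\,(v_\varphi+o(1)).$$
With (4), this shows that $\mathbb E_n[\Sigma^2]/(n'-n)\to v_\varphi(\lambda)$ almost surely. Since $l_n^5=o(\sqrt{n'-n})$, it follows that
$$\mathbb E_n[V_{n'}-V_n]=\mathbb E_n[(M_{n'}-M_n)^2]=(n'-n)(v_\varphi(\lambda)+o(1)).$$

Finally, the variables $V_{n'}-V_n-\mathbb E_n[V_{n'}-V_n]$ are martingale differences in $b$, of size $O(b\log^8b)$. By the martingale strong law, their partial sums are $o(b^2)$ almost surely. So $V_{b^2}/b^2\to v_\varphi(\lambda)$, and the monotonicity of $V_n$ concludes the proof. ∎

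### End of the proof of Theorem D

Stout's theorem [St] states the following. Suppose a martingale satisfies $V_n\to\infty$ almost surely and
$$|M_n-M_{n-1}|\le K_n\sqrt{V_n/\log\log \max(V_n,e^2)},$$
where $K_n$ is predictable and tends to $0$ almost surely. Then $\limsup M_n/\sqrt{2V_n\log\log V_n}=1$ almost surely.

To allow $v_\varphi(\lambda)=0$, we apply this to $\pm M_n+\epsilon M'_n$, where $M'_n$ is an independent simple random walk. This martingale has conditional variance $V_n+\epsilon^2n$, and (8) gives the hypothesis on the increments. By Lemma 4 and the classical law for $M'_n$,
$$\Big|\limsup_{n\to\infty}\frac{\pm M_n}{\sqrt{2n\log\log n}}-\sqrt{v_\varphi(\lambda)+\epsilon^2}\,\Big|\le\epsilon .$$
Letting $\epsilon\to0$ and using (9) gives the first part of (b).

For $|h|\le n^{2/3}$, Azuma's inequality and (8) give
$$\operatorname{Prob}\big(|M_{n+h}-M_n|>n^{2/5}\big)\le2\exp(-cn^{2/15}l_n^{-8}).$$
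The Borel–Cantelli lemma and (9) give the second part of (b). Both conclusions concern $x$ alone, and $\chi$ was arbitrary, so they hold $\sigma$-almost everywhere.

Part (c) follows from (b), applied to a countable dense set of Lipschitz functions on $X$.

For (d), put $y=f_\lambda^{n_0}(z_i)$. For $1\le r\le s$, let $u_\ell=\log\|\bigwedge^rDf_\lambda^\ell\|$. Subadditivity gives
$$u_n(y)\le\frac1\ell\sum_{j=0}^{n-\ell}u_\ell(f_\lambda^jy)+C\ell .$$
Since $u_\ell$ is upper semicontinuous, (c) yields $\limsup u_n(y)/n\le\ell^{-1}\int u_\ell\,d\mu_\lambda$. The right side tends to $L_1+\dots+L_r$ as $\ell\to\infty$. Taking $r=1$ gives the upper bound in (d).

By (b), the Jacobian of $f_\lambda^n$ at $y$ has exponential growth rate $L_1+\dots+L_s$. The least singular value is the modulus of this Jacobian divided by $\|\bigwedge^{s-1}Df^n_\lambda\|$. This gives the lower bound. ∎

### Proof of Theorem A

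From now on $s=1$. Let $\iota(\lambda)=(\lambda,\mathbf a_0(\lambda))$ and $R=\iota_*(\beta^{m-k})$. Since $(a_{i,n}^*\omega_{FS})^2=0$,
$$\nu_n:=\iota^*T_n^k\wedge\beta^{m-k}=d^{-nk}\,a_{1,n}^*\omega_{FS}\wedge\dots\wedge a_{k,n}^*\omega_{FS}\wedge\beta^{m-k}.$$
The potentials converge uniformly, so $\sigma=\iota_*\nu$.

The measure $\nu$ is a product of currents with continuous potentials. It therefore gives no mass to proper analytic subsets. Hence, for almost every $\lambda$, no point $a_{i,n}(\lambda)$ is critical. Theorem D with $\varphi=\log J_i$ now gives Theorem A. ∎

## 5. Almost sure transversality

Let $\mathfrak s_n(\lambda)$ be the least of the $k$ singular values of $D\mathbf a_n(\lambda)$.

**Lemma 5.** *For $\nu$-almost every $\lambda$, we have $\limsup_nd^{-n}(1+\mathfrak s_n(\lambda)^2)>0$.*

*Proof.* Using the spherical metric on the targets, define
$$P_n=\Big\|\bigwedge_i\mathrm da_{i,n}\Big\|^2,\qquad Q_n=1+\sum_i\Big\|\bigwedge_{j\ne i}\mathrm da_{j,n}\Big\|^2,\qquad u_n=\log\frac{P_n+d^nQ_n}{P_n+Q_n}\ge0 .$$
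Then $P_n$ and $Q_n-1$ are the elementary symmetric functions of degrees $k$ and $k-1$ in the squared singular values. So $P_n\le\mathfrak s_n^2Q_n$, and hence
$$u_n\ge\log\frac{d^n}{1+\mathfrak s_n^2}.$$
By Fatou's lemma, it suffices to show that $\int\chi u_n\,d\nu$ is bounded, for each test function $\chi\ge0$ on $B$.

We first integrate against $\nu_n$. We have $\nu_n=c\,d^{-nk}P_n\beta^m$ for a constant $c$, and $u_nP_n\le d^nQ_n$. By CLN,
$$\int\chi u_n\,d\nu_n\le Cd^{-n(k-1)}\int_BQ_n\,\beta^m\le C.\tag{10}$$

Next we compare $\nu_n$ with $\nu$. Choose holomorphic lifts near $\overline{B'}$, and put
$$\tilde a_{i,n}=\tilde f_\lambda^n(\tilde a_i)\in\mathbb C^2\setminus\{0\},\qquad G_{i,n}=d^{-n}\log\|\tilde a_{i,n}\|.$$
The function $G_{i,n}$ is a potential of $d^{-n}a_{i,n}^*\omega_{FS}$. It lies within $O(d^{-n})$ of a potential of $T_{a_i}$.

If $\tilde a=(x,y)$, then in the spherical metric $\mathrm da$ is represented, up to a unimodular factor, by $(x\,\mathrm dy-y\,\mathrm dx)/\|\tilde a\|^2$. So for $t>0$, the function $(P_n+tQ_n)\prod_i\|\tilde a_{i,n}\|^4$ is a nowhere vanishing sum of squared moduli of holomorphic functions. Therefore
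$$U_{n,t}=d^{-n}\log(P_n+tQ_n)+4\sum_iG_{i,n}$$
is smooth and plurisubharmonic. For $t\in\{1,d^n\}$ these functions are uniformly bounded on $B'$, since $1\le P_n+tQ_n\le Ce^{Cn}$. After adding a common constant, we may assume they are nonnegative.

Each such $U$ satisfies $2\,\mathrm dU\wedge d^cU\le dd^c(U^2)$. By Cauchy–Schwarz,
$$\pm dd^c(\chi U)\le C\,dd^c(|\lambda|^2+U+U^2).$$
The forms on the right make up a bounded collection. So (P1), applied on $B'$ to the current $\beta^{m-k}$, gives $|\int\chi U\,d(\nu-\nu_n)|\le Cd^{-n}$.

Since $u_n=d^n(U_{n,d^n}-U_{n,1})$, we get $|\int\chi u_n\,d(\nu-\nu_n)|\le C$. Together with (10), this proves the lemma. ∎

Fix a parameter satisfying Theorem A and Lemma 5, translate it to $0$, and write $L=L(0)$. Constants may now depend on this parameter. We omit the index $i$ when discussing a single marked point.

For each $n$, take a coordinate $w$ centered at $a_n(0)$, obtained from the standard coordinate by a rotation of the sphere. Let $w_n(\lambda)$ be the coordinate of $a_n(\lambda)$. We can choose the rotations successively so that
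$$w_{n+1}=b_nw_n+\ell_n(\lambda)+O(|w_n|^2+|\lambda|^2),\qquad b_n=f_0^\#(a_n(0))>0.\tag{11}$$
Here the $\ell_n$ are uniformly bounded linear forms. The expansion holds for $(\lambda,w_n)$ in a fixed neighbourhood of the origin, uniformly in $n$.

Put $D_n=b_0\cdots b_{n-1}$. Theorem A gives
$$D_n=e^{nL+o(n)},\qquad b_n\ge c(n+1)^{-A}.\tag{12}$$
Differentiating (11) gives the usual transfer formula (compare [AGMV, DGV]):
$$\mathrm dw_n(0)=D_n\tau^{(n)},\qquad\tau^{(n)}=\mathrm dw_0(0)+\sum_{j<n}\frac{\ell_j}{D_{j+1}} .$$
By (12), $\tau^{(n)}$ converges to a linear form $\tau$, and $D_n\|\tau-\tau^{(n)}\|\le e^{o(n)}$.

*The forms $\tau_1,\dots,\tau_k$ are linearly independent.* Otherwise $D\mathbf a_n(0)$ would lie within $e^{o(n)}$ of the matrix with rows $D_{i,n}\tau_i$, which has rank less than $k$. This would give $\mathfrak s_n(0)\le e^{o(n)}$, contradicting Lemma 5.

Thus $D\mathbf a_n(0)$ is the product of $\operatorname{diag}(D_{i,n})$ and a matrix converging to one of rank $k$. By (12), all its singular values are $e^{nL+o(n)}$. This proves the first assertion of Theorem B.

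## 6. The measure of small balls

We need one more almost sure property. Put $A'=A+3$, and write $\mathbb D(z,r)$ for a spherical disc.

**Lemma 6.** *For $\nu$-almost every $\lambda\in B$, every $i$ and all large $n$,*
$$\mu_\lambda\big(\mathbb D(a_{i,n}(\lambda),n^{-A'})\big)\ge n^{-2A'-2}.$$

*Proof.* Define
$$\mathfrak m_n(\lambda,z)=\int\zeta\big(n^{A'}\operatorname{dist}(z_i,y)\big)\,d\mu_\lambda(y),\qquad\phi_n=\zeta\big(n^{2A'+2}\mathfrak m_n/2\big).$$
By Lemma 1, the $C^\alpha$ norm of $\phi_n$ grows at most polynomially.

Partition the sphere into $O(n^{2A'})$ Borel sets of diameter at most $n^{-A'}/2$. If $\phi_n(\lambda,z)\ne0$, the piece containing $z_i$ has $\mu_\lambda$-measure less than $2n^{-2A'-2}$. So $\bar\phi_n\le Cn^{-2}$.

By Lemma 3, almost surely $\phi_n(\lambda,\mathbf a_n(\lambda))<1$ for large $n$. Then $\mathfrak m_n(\lambda,\mathbf a_n(\lambda))> n^{-2A'-2}$, which implies the claim. ∎

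We keep the parameter $0$ and the notation of §5. We assume in addition that this parameter satisfies Lemma 6, and Theorem D(b) for each $\log J_i$ and for $\sum_i\log J_i$.

For small $r$, put
$$t=\log(1/r),\qquad\delta=t^{-A-2},\qquad n_i=\min\{n:\ rD_{i,n}\ge\delta\},\qquad\kappa_i=rD_{i,n_i}.$$
Then $\delta\le\kappa_i\le C\delta$, and $n_i\sim t/L$ by (12). The next lemma is a phase–parameter distortion estimate, in the spirit of those in [AGMV, JX].

**Lemma 7.** *As $r\to0$, the holomorphic functions $h_i(y)=w_{i,n_i}(ry)/\kappa_i$ converge to $\tau_i(y)$, uniformly on $|y|\le2$.*

*Proof.* Omit $i$, write $n=n_i$, and let $K=1+2\sup_j\|\tau^{(j)}\|$. For $|\lambda|\le2r$, put
$$e_j=w_j(\lambda)/D_j-\tau^{(j)}(\lambda).$$
Then $e_0=O(r^2)$. Suppose that $j<n$ and $|e_j|\le r$. Then $|w_j|\le KrD_j\le K\delta$, so (11) applies and gives
$$|e_{j+1}-e_j|\le C\,\frac{K^2r^2D_j^2+r^2}{D_{j+1}}\le Cr\Big(\frac{K^2\delta}{b_j}+\frac r{D_{j+1}}\Big).$$
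By (12), the sum of the right sides over $j<n$ is at most $C'r(\delta n^{A+1}+r)=O(r/t)$. For small $r$, induction therefore shows that $|e_j|\le r$ for all $j\le n$, and that $e_n=O(r/t)$. Since $\tau^{(n)}\to\tau$, the lemma follows. ∎

**Lemma 8.** *As $r\to0$,*
$$\log\nu(B(0,r))=-2(m-k)t-(n_1+\dots+n_k)\log d+O(\log t).$$

*Proof.* In the coordinate centered at $a_{i,n_i}(0)$, write $\widehat T=dd^cH_i(\lambda,w)$ for $|w|<1$. The potentials $H_i$ can be taken bounded in $C^\alpha$ independently of $r$, and $dd^cH_i(0,\cdot)=\mu_0$. On $|y|<2$, consider the uniformly bounded plurisubharmonic functions
$$U_i(y)=H_i(ry,\kappa_ih_i(y)),\qquad U_i^0(y)=H_i(0,\kappa_ih_i(y)).$$
They satisfy $|U_i-U_i^0|\le Cr^\alpha$. Since $T_{a_{i,n}}=d^nT_{a_i}$, the substitution $\lambda=ry$ gives
$$\nu(B(0,r))=r^{2(m-k)}d^{-\sum n_i}\,I(r),\qquad I(r)=\int_{|y|<1}\bigwedge_idd^cU_i\wedge\beta^{m-k}.$$
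By CLN, $I(r)\le C$. It remains to show that $I(r)\ge t^{-C}$.

Apply (P1) with a cut-off supported in the unit ball and equal to $1$ on $|y|\le\frac12$. This gives
$$I(r)\ge\int_{|y|<1/2}\bigwedge_idd^cU_i^0\wedge\beta^{m-k}-Cr^\alpha .$$

After permuting the coordinates, $(\tau_1,\dots,\tau_k,y_{k+1},\dots,y_m)$ is a linear isomorphism. By Lemma 7 and Cauchy's estimates, the map
$$\Phi=(h_1,\dots,h_k,y_{k+1},\dots,y_m)$$
converges to it in $C^1$ on the unit ball. So for small $r$, $\Phi$ is injective on $\{|y|<\frac12\}$, and the image of this ball contains a fixed polydisc centered at $0$.

We have $\beta^{m-k}\ge\bigwedge_{j>k}dd^c|y_j|^2$. In the coordinates $\Phi$, the measure $\bigwedge_idd^cU_i^0\wedge\bigwedge_{j>k}dd^c|y_j|^2$ is a product. Its first $k$ factors are copies of $\mu_0$ dilated by $\kappa_i^{-1}$, and the others are multiples of Lebesgue measure. Hence, for some $c>0$,
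$$I(r)\ge c\prod_i\mu_0\big(\mathbb D(a_{i,n_i}(0),c\delta)\big)-Cr^\alpha .$$
For small $r$ we have $c\delta\ge n_i^{-A'}$. So Lemma 6 bounds the product below by a fixed negative power of $t$. The error $r^\alpha=e^{-\alpha t}$ is negligible in comparison. ∎

### End of the proof of Theorem B

Let $S_i(n)=\log D_{i,n}-nL$. Since $\delta\le\kappa_i\le C\delta$,
$$n_iL+S_i(n_i)=t+O(\log t).$$
Put $n=\lfloor t/L\rfloor$. Theorem A gives $|n_i-n|=O(\sqrt{n\log\log n})$. The increment bound in Theorem D(b) then gives $S_i(n_i)=S_i(n)+O(n^{2/5})$. Substituting in Lemma 8, we obtain
$$\log\nu(B(0,r))=-\Delta(0)\,t+\frac{\log d}{L}\sum_{i=1}^kS_i(n)+O(t^{2/5}).$$

The sum $\sum_iS_i(n)$ is the centered Birkhoff sum of $\varphi=\sum_i\log J_i$. Since $\mu_0^{\otimes k}$ is a product measure, $v_\varphi(0)=kv(0)$. As $r\to0$, the integer $n$ takes every large value, and $n\log\log n\sim L^{-1}t\log\log t$. Theorem D(b) therefore gives the last formula of Theorem B, and with it the pointwise dimension. ∎

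## 7. Proof of Corollary C

Let $m=2d-2$ for rational maps and $m=d-1$ for polynomials. Since $L$ is continuous, the bifurcation measure $(dd^cL)^m$ gives no mass to proper analytic subsets. Outside such a subset, the moduli space is locally the base of a holomorphic family with simple marked critical points $c_1,\dots,c_m$. In the polynomial case these are the finite critical points.

DeMarco's formula [DM] states that $dd^cL=\sum_iT_{c_i}$. We also have $T_{c_i}\wedge T_{c_i}=0$, because the approximating forms $d^{-n}c_{i,n}^*\omega_{FS}$ have square zero. The critical values $a_i=f(c_i)$ satisfy $T_{a_i}=d\cdot T_{c_i}$. Hence
$$(dd^cL)^m=m!\,d^{-m}\,T_{a_1}\wedge\dots\wedge T_{a_m}.$$

Each relation $f^n(c_i)=c_j$ with $n\ge1$ defines a proper subvariety of moduli space, so the $a_i$ are non-precritical. Theorems A and B with $k=m$ give the assertions for rational maps.

For polynomials, the bifurcation measure is supported in the connectedness locus, where $L=\log d$ (see [DF]). So the exponents equal $\log d$, and $\Delta=d-1$. ∎
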